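\documentclass[a4paper]{amsart}
\usepackage{amssymb, mathtools, hyperref}

\theoremstyle{definition}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prop}[lma]{Proposition}
\newtheorem{df}[lma]{Definition}
\newtheorem{rem}[lma]{Remark}
\newtheorem{nota}[lma]{Notation}
\newtheorem{thmintro}{Theorem}
\renewcommand*{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ca}{$C^*$-algebra}

\title[Finite and infinite projections in groupoid $C^*$-algebras]
{A simple groupoid $C^*$-algebra with a finite and an infinite projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
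For every $n\geq 1$, we construct a minimal, effective, amenable, Hausdorff
\'etale groupoid with compact metrizable unit space whose (untwisted) \ca\ $A$
has the following property: $M_k(A)$ is finite for $k\leq n$ and properly
infinite for $k>n$. Thus a simple nuclear \ca\ generated by partial
homeomorphisms of a compact space need not be either stably finite or purely
infinite. This dichotomy was recently shown to hold for zero-dimensional unit
spaces. A variant of the construction gives a minimal, principal, amenable
\'etale groupoid which fails dynamical comparison, although its \ca\ is a
Kirchberg algebra.
\end{abstract}

\maketitle

\section{Introduction}

A simple nuclear \ca\ which is covered by the classification theorems is either
stably finite or purely infinite, and in the second case it is determined by
its $K$-theory. This dichotomy is not automatic. Building on the work of
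Villadsen \cite{Vil}, R{\o}rdam \cite{Ror} used Euler classes of line bundles to
construct a simple nuclear \ca\ containing both a finite and an infinite
projection; see \cite{MZ} for a recent example of a related kind.

It is natural to ask whether this can happen for the algebras that come from
topological dynamics. Group actions, partial actions and actions of inverse
semigroups by partial homeomorphisms all give rise to \'etale groupoids (see
\cite{Aba} for partial actions), and no line bundle enters the definition of
their \ca s. For these algebras, the dichotomy was proved under an
unperforation hypothesis on the type semigroup in \cite{RS, BL, KMP}, and Ma
\cite{Ma} showed that dynamical comparison yields pure infiniteness when there
are no invariant measures. Gardella, Geffen, Kranz and Naryshkin \cite{GGKN}
established comparison for the amenable minimal actions of many nonamenable
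groups, on spaces of arbitrary dimension, and conjectured it for all of them.
Geffen, Hua and Kranz \cite{GHK} proved it for minimal non-injective local
homeomorphisms of finite-dimensional spaces.

Comparison can fail for minimal Cantor actions \cite{BP}, but not for amenable
ones. Following the work of Glasner and Liu \cite{GL}, it was shown by Elek and
Tim\'ar \cite{ET} in the principal case, and by Liu, Ma and Wu \cite{LMW} in
general, that minimal amenable \'etale groupoids over the Cantor set have
comparison. In particular, if such a groupoid is effective, then its \ca\ is
stably finite or purely infinite. In this work we show that both conclusions
fail for general compact unit spaces.

Our starting point is the structure of systems with finite orbits. Abadie,
Gardella and Geffen \cite[Theorem~C]{AGG} showed that the crossed product of a
decomposable partial action is a direct sum of full matrix algebras over
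crossed products by finite groups. For groupoids, something else can happen.
Let $P$ be the real projective plane, and consider the groupoid with unit space
$P\times\{1,2\}$ and isotropy $\Z_2$ everywhere, in which the arrows from the
first copy of $P$ to the second one form the double cover $S^2\to P$. Its \ca\
splits over the two characters of $\Z_2$ as
\[M_2(C(P))\oplus \mathrm{End}(\C\oplus L),\]
where $L$ is the complexified tautological line bundle. In the second summand,
the two copies of $P$ give inequivalent projections. Line bundles can therefore
be hidden in the isotropy of an untwisted groupoid.

It is not clear that this phenomenon is compatible with simplicity. Simplicity
forces the isotropy to disappear on a dense set. Where a copy of $\Z_2$
disappears, its trivial character becomes visible and the ranks of all bundles
double. In the absence of traces, such errors cannot be disregarded for being
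small. We deal with this by using infinitely many copies of $\Z_2$, of which
only finitely many are lost at a time, and by giving independent parameters to
the branches that each loss creates.

\begin{thmintro}\label{thmA}
Let $n\geq 1$. There is a second countable, Hausdorff, \'etale groupoid $\cG$
with compact unit space, which is minimal, effective and amenable, such that
$M_k(C^*(\cG))$ is finite for $k\leq n$ and properly infinite for $k>n$.
\end{thmintro}

The algebra $C^*(\cG)$ is simple, separable, unital and nuclear, and satisfies
the UCT. To our knowledge, it is the first simple \ca\ of an untwisted \'etale
groupoid known to be neither stably finite nor purely infinite. It follows that
$K$-theory does not classify the traceless simple algebras of amenable \'etale
groupoids; see Corollary~\ref{cor:K}.

Removing the isotropy from the construction restores pure infiniteness, but it
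does not restore comparison. In particular, the converse of Ma's theorem is
false.

\begin{thmintro}\label{thmB}
There is a second countable, Hausdorff, \'etale groupoid $\cH$ with compact
unit space, which is minimal, principal and amenable, such that $C^*(\cH)$ is a
Kirchberg algebra and $\cH$ does not have dynamical comparison.
\end{thmintro}

The strategy of preserving an Euler class while finitely many coordinates at a
time are evaluated at points is due to R{\o}rdam \cite{Ror}. We carry it out
on a Fock module with infinitely many edges, as in Kumjian's construction of
simple Toeplitz algebras \cite{Kum}. The groupoids are modeled on those of
self-similar actions and groupoid correspondences \cite{Nek, EP, AKM}. That
stabilizers of a topologically free system can obstruct regularity was
discovered, in a different context, by Joseph \cite{Jos}.

The groupoid in Theorem~\ref{thmA} is not principal, and neither of our
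groupoids comes from a partial action of a group (Remark~\ref{rem:partial}). We
do not decide the dichotomy within these two classes.

\medskip

We write $C^*(\cG)$ for the reduced \ca\ of a second countable Hausdorff
\'etale groupoid $\cG$. Recall that $\cG$ is \emph{effective} if the interior
of its isotropy is $\cG^{(0)}$. We use the following standard facts.
\begin{enumerate}
\item[(F1)] If $\cG$ is effective, then every nonzero positive element of
$C^*(\cG)$ Cuntz-dominates a nonzero positive function in $C_0(\cG^{(0)})$
\cite{BCS}. If $\cG$ is also minimal, then $C^*(\cG)$ is simple.
\item[(F2)] $\cG$ is amenable if and only if $C^*(\cG)$ is nuclear
\cite[Theorem~5.6.18]{BO}. In this case $C^*(\cG)$ satisfies the UCT \cite{Tu}.
\item[(F3)] The universal Toeplitz algebra of a $C^*$-correspondence over a
nuclear \ca\ is nuclear \cite[Theorem~7.2]{Kat}.
\item[(F4)] Infinite projections in simple \ca s are properly infinite
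\cite{Cun}.
\end{enumerate}

\section{Labelled trees}

In this section, we construct a compact space of labelled trees together with
an action of an infinite abelian $2$-group. We fix $n\geq 1$ for the rest of
this work.

\begin{nota}
Set $\Lambda=\bigoplus_{i\geq 1}\Z_2$, with basis $z_1,z_2,\ldots$. We write
$\Lambda_{\leq k}$ and $\Lambda_{>k}$ for the spans of the $z_i$ with $i\leq k$
and $i>k$, respectively. A \emph{type} is a positive integer. Set
\[k_e=0 \ \mbox{ for } e\leq 2n+2, \qquad k_e=k_{e-1}+e \ \mbox{ for } e>2n+2,\]
and abbreviate $z_{k_e+1}$ to $\zeta_e$. A \emph{letter of type $e$} is a pair
$(e,\alpha)$ with $\alpha\in\Lambda_{\leq k_e+1}$. Let $V$ be the rooted tree
of finite words in these letters. The \emph{pattern} of a word is the sequence
of the types of its letters. Only finitely many words have a given pattern.

A \emph{slot} is a pair $(v,e)$ consisting of a word and a type, and its
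\emph{depth} is the length $|v|$. A word \emph{passes through} $(v,e)$ if it
begins with $v(e,\alpha)$ for some $\alpha$.
\end{nota}

Define $\rho_e\colon\Lambda\to\Lambda$ by $\rho_e(z_i)=0$ for $i\leq k_e+1$,
and $\rho_e(z_i)=z_{i-1}$ otherwise. Its image is $\Lambda_{>k_e}$. We let
$\Lambda$ act on $V$ by the recursion
\[\lambda\big((e,\alpha)w\big)=(e,\alpha+\lambda')\big(\rho_e(\lambda)w\big),\]
where $\lambda'$ is the component of $\lambda$ in $\Lambda_{\leq k_e+1}$. For a
word $v$ with pattern $(e_1,\ldots,e_j)$, set
$\lambda|_v=\rho_{e_j}\cdots\rho_{e_1}(\lambda)$, so that
$\lambda(vw)=(\lambda v)(\lambda|_vw)$. Finally, define
\[\ell(\emptyset)=0 \quad\mbox{and}\quad
\ell(v(e,\alpha))=\max\{\ell(v)-1,k_e\}.\]
The next lemma shows that $\ell(v)$ counts the copies of $\Z_2$ which are lost
at $v$.

\begin{lma}\label{lma:stab}
The stabilizer of $v\in V$ is $\Lambda_{>\ell(v)+|v|}$, and
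$z_{i+|v|}|_v=z_i$ for all $i>\ell(v)$. In particular,
$\lambda\mapsto\lambda|_v$ maps the stabilizer isomorphically onto
$\Lambda_{>\ell(v)}$, and it has finite kernel and cokernel as an endomorphism
of $\Lambda$.
\end{lma}
\begin{proof}
We use induction on $|v|$. An element $\lambda$ fixes $v'=v(e,\alpha)$ if and
only if it fixes $v$ and $\lambda|_v\in\Lambda_{>k_e+1}$. Since
$\max\{\ell(v),k_e+1\}=\ell(v')+1$, this means that
$\lambda\in\Lambda_{>\ell(v')+|v'|}$. For $i>\ell(v')$, we get
$z_{i+|v'|}|_{v'}=\rho_e(z_{i+1})=z_i$.
\end{proof}

For $e\leq 2n+2$, set $F_e=\emptyset$. For $e>2n+2$, let $F_e$ be the finite
set of slots $(w,f)$ such that $|w|$, $f$, and all types in $w$ are less than
$e$. These sets increase to the set of all slots. For $(w,f)\in F_e$ we have
$\ell(w)+|w|\leq k_e$, and hence
\begin{equation}\label{eq:fix}
\Lambda_{>k_e} \mbox{ fixes every slot in } F_e.
\end{equation}

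\begin{df}
A slot $(v,f)$ is \emph{frozen} if $v=v'aw$, where $a$ is a letter of some type
$e$ and $(w,f)\in F_e$. We then say that $a$ \emph{freezes} the slot; note that
$f<e$. A slot $(v,f)$ is \emph{fresh} if it is not frozen and
$k_f\geq\ell(v)$. Let $R_e$ be the set of words $w$ such that $(e,0)w$ passes
through no fresh slot other than $(\emptyset,e)$.
\end{df}

These notions depend only on patterns and types. All slots of depth zero are
fresh.

\begin{lma}\label{lma:runs}
Let $(v,e)$ be a slot.
\begin{enumerate}
\item If $(v,e)$ is not frozen, then $(v(e,\alpha)w,f)$ is frozen if and only
if $((e,0)w,f)$ is. If $(v,e)$ is fresh, then the same holds for freshness, and
$\ell(v(e,\alpha)w)=\ell((e,0)w)$.
\item The set $R_e$ is finite, and $\ell((e,0)w)\leq k_e$ for all $w\in R_e$.
If $e\leq 2n+2$, then $R_e$ contains only the empty word.
\end{enumerate}
\end{lma}
\begin{proof}
(1). If $(u,f)$ belongs to some $F_{e'}$, then so does every slot through which
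$u$ passes. Thus a letter of $v$ which freezes $(v(e,\alpha)w,f)$ also freezes
$(v,e)$. This gives the first assertion. If $(v,e)$ is fresh, then
$\ell(v(e,\alpha))=k_e=\ell((e,0))$, and the rest follows.

(2). By induction on its length, a word $w\in R_e$ involves only types less
than $e$ and satisfies $\ell((e,0)w)\leq k_e$. Indeed, if the slot
$((e,0)w,f)$ is not fresh, then either it is frozen or $k_f<k_e$, and in both
cases $f<e$. Thus $R_e$ is a finitely branching tree.

Suppose that it has an infinite branch, and let $f$ be the largest type
occurring infinitely often in it. Only finitely many letters of type greater
than $f$ occur, and each of them freezes finitely many slots. Moreover,
$\ell\leq k_f$ from some point on. Hence the branch passes through a fresh slot
of type $f$, which is a contradiction. By K\"onig's lemma, $R_e$ is finite.
Finally, if $e\leq 2n+2$, then all slots $((e,0),f)$ are fresh.
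\end{proof}

Set $N_e=4^{k_e}|R_e|$, and let $S_e$ be the unit sphere in $\R^{2nN_e+1}$.
Thus $S_e=S^{2n}$ for $e\leq 2n+2$. A \emph{labelling} is an element of the
compact metrizable space $\cL=\prod_{(v,e)}S_e$. For $b\in\cL$, $v\in V$ and
$\lambda\in\Lambda$, we define labellings $b_v$ and $\lambda b$ by
\[b_v(w,e)=b(vw,e) \quad\mbox{and}\quad (\lambda b)(\lambda w,e)=b(w,e).\]
Fix a sequence $(c_e)_{e\geq1}$ in $\cL$ which visits every nonempty open set
infinitely often.

\begin{df}\label{df:adm}
For a frozen slot $(v,f)$, write $v=v'aw$, where $a$ is the last letter of $v$
that freezes it, and let $e$ be the type of $a$. A labelling $b$ is
\emph{admissible} if $b(v,f)=c_e(w,f)$ for every frozen slot $(v,f)$. We write
$\cL_0$ for the set of admissible labellings.
\end{df}

Thus $\cL_0$ is the product of the spheres over the slots that are not frozen.
It is closed under $b\mapsto b_v$. By \eqref{eq:fix}, the prescribed values are
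constant on $\Lambda$-orbits of slots. Hence $\cL_0$ is $\Lambda$-invariant,
and its fixed point set $\cL_0^\Lambda$ is a product of spheres, one for each
$\Lambda$-orbit of slots that are not frozen.

We now tie the sign of a label to the order of the subtrees below it. A
function $g$ from the set of slots to $\Z_2$ acts on $V$ and on $\cL$ by
\[g\big(v(e,\alpha)\big)=(gv)\big(e,\alpha+g(v,e)\zeta_e\big)
\quad\mbox{and}\quad (gb)(gv,e)=(-1)^{g(v,e)}b(v,e).\]
These functions form a compact group $W$, with $(gh)(v,e)=g(hv,e)+h(v,e)$. It
acts continuously and preserves patterns. The action on $\cL$ is free: if
$gb=b$, then $g=0$ by induction on the depth. With $g|_v(w,e)=g(vw,e)$, the
definitions give
\begin{equation}\label{eq:selfsim}
g(vw)=(gv)(g|_vw),\qquad (gb)_{gv}=g|_vb_v,\qquad
(\lambda b)_{\lambda v}=\lambda|_vb_v.
\end{equation}
Moreover, $\lambda g\lambda^{-1}$ acts on both $V$ and $\cL$ as the element
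$(v,e)\mapsto g(\lambda v,e)$ of $W$.

\begin{nota}
Set $\Omega=W\cL_0$ and $B=\Omega/W$. The compact set $\Omega$ is
$\Lambda$-invariant and closed under $b\mapsto b_v$, and $B$ is a compact
metrizable $\Lambda$-space. We write $[b]$ for the class of $b\in\Omega$.
\end{nota}

\begin{lma}\label{lma:dense}
Let $O\subseteq B$ be nonempty and open. There are infinitely many types $e$
such that $[b_a]\in O$ for all $b\in\Omega$ and all letters $a$ of type $e$.
\end{lma}
\begin{proof}
The preimage of $O$ in $\cL_0$ contains a nonempty set defined by open
conditions at finitely many slots that are not frozen. For infinitely many $e$,
these slots belong to $F_e$ and $c_e$ satisfies the conditions. If $b\in\cL_0$
and $a$ has such a type $e$, then $b_a$ agrees with $c_e$ at these slots by
Definition~\ref{df:adm}. The case $b\in\Omega$ follows from \eqref{eq:selfsim}.
\end{proof}

\section{The groupoids}

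In this section, $\Delta$ denotes either $\Lambda$ or its trivial subgroup. We
construct a groupoid $\cG_\Delta$, and show that it is Hausdorff, effective,
minimal and amenable.

Set $T=(\Omega\times V\times\Delta)/W$, where $g(b,v,\mu)=(gb,gv,\mu)$. For
$\xi=[b,v,\mu]\in T$, set
\[|\xi|=|v|,\qquad s(\xi)=[b],\qquad r(\xi)=[\mu b_v],\]
and write $T^j$ for the set of elements of length $j$. Fixing $\mu$ and the
pattern of $v$ gives a compact open subset of $T$, which we call a
\emph{piece}. Since $W$ acts freely on $\Omega$, the map $s$ is a finite
covering on each piece, and $(v,\mu)\mapsto[b,v,\mu]$ is a bijection from
$V\times\Delta$ onto $s^{-1}([b])$. We define $\xi\eta$, whenever
$s(\xi)=r(\eta)$, by
\begin{equation}\label{eq:product}
[\mu b_v,w,\nu]\cdot[b,v,\mu]=[b,v(\mu w),\nu+\mu|_w].
\end{equation}
It follows from \eqref{eq:selfsim} that this does not depend on the
representative $b$, and that it makes $T$ a topological category with object
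space $B$. The subcategory $T^0$ is the transformation groupoid of
$\Delta\curvearrowright B$. Multiplication by its elements gives commuting
actions of $\Delta$ on $T$, namely
\[\lambda[b,v,\mu]=[b,v,\lambda+\mu]\quad\mbox{and}\quad
[b,v,\mu]\lambda=[\lambda b,\lambda v,\mu+\lambda|_v].\]
Let $p\colon T^j\to X_j$ be the quotient map for the right action. We identify
$X_0$ with $B$ via $r$.

\begin{lma}\label{lma:cat}
\begin{enumerate}
\item Both actions are free, and $p$ is a covering map. The space $X_j$ is a
disjoint union of compact open sets, indexed by the patterns of length $j$.
\item Every $\omega\in T^{i+j}$ factors as $\xi\eta$, with $\xi\in T^i$ and
$\eta\in T^j$ depending continuously on $\omega$. Its other factorizations with
these lengths are $(\xi\lambda)(\lambda\eta)$, for $\lambda\in\Delta$. In
particular, $T$ is left cancellative.
\end{enumerate}
\end{lma}
\begin{proof}
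(1). The left action is clearly free. Suppose that $[b,v,\mu]\lambda=[b,v,\mu]$.
Then $\lambda|_v=0$, and there is $g\in W$ such that $g\lambda$ fixes both $b$
and $v$. Write $v=av'$, with $a$ of type $e$. Comparing labels at
$(\emptyset,e)$ gives $g(\emptyset,e)=0$, so $\lambda a=a$, and
$g|_a\lambda|_a$ fixes $b_a$ and $v'$. By induction we get $\lambda v=v$, and
thus $\lambda=0$ by Lemma~\ref{lma:stab}. The same lemma shows that $\Delta$
permutes the pieces of a given pattern with finite stabilizers and finitely
many orbits, which implies the remaining assertions.

(2). Write $\omega=[b,vw,\nu]$ with $|v|=j$, and set $\xi=[b_v,w,\nu]$ and
$\eta=[b,v,0]$. By \eqref{eq:product}, the second factor in any factorization
has the form $[b,v,\lambda]$, and then the first one is $\xi\lambda$.
\end{proof}

By part~(2), there are continuous maps $\pi\colon X_{j+1}\to X_j$ given by
$\pi(p(\xi\eta))=p(\xi)$, for $\xi\in T^j$ and $\eta\in T^1$. A \emph{path} is
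a nonempty, finite or infinite sequence $x=(x_0,x_1,\ldots)$ with $x_j\in X_j$
and $\pi(x_{j+1})=x_j$. Regarding undefined coordinates as $\infty$, the set
$X$ of paths is a closed subset of the product of the one-point
compactifications of the $X_j$. Thus $X$ is compact and metrizable, and the
finite paths are dense in it. We identify $B$ with the closed set of paths of
length zero.

Let $\xi\in T^i$ and $x\in X$ satisfy $x_0=s(\xi)$. We define the path $\xi x$
by $(\xi x)_{i+j}=p(\xi\eta)$ whenever $x_j=p(\eta)$, the earlier coordinates
being obtained by applying $\pi$. A \emph{slice} is an open subset $U$ of a
piece on which $s$ and $p$ are injective. By Lemma~\ref{lma:cat}, a slice
$U\subseteq T^i$ defines a homeomorphism between open sets
\[\theta_U\colon\{x\colon x_0\in s(U)\}\to\{y\colon y_i\in p(U)\},\qquad
\theta_U(x)=\xi x,\]
where $\xi$ is the element of $U$ with $s(\xi)=x_0$. For $\xi,\eta\in T$ with
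$s(\xi)=s(\eta)=x_0$, we write $\langle\xi,x,\eta\rangle$ for the germ of
$\theta_U\theta_{U'}^{-1}$ at $\eta x$, where $U$ and $U'$ are slices
containing $\xi$ and $\eta$. We write $\langle\xi,x\rangle$ when $\eta$ is an
identity. Note that
$\langle\xi\omega,x,\eta\omega\rangle=\langle\xi,\omega x,\eta\rangle$.

These germs are closed under composition. Indeed, if $\eta x=\xi'x'$ and, say,
$|\eta|\leq|\xi'|$, then $\xi'=\eta\omega$ and $x=\omega x'$ for some
$\omega\in T$, and thus
\[\langle\xi,x,\eta\rangle\langle\xi',x',\eta'\rangle=
\langle\xi\omega,x',\eta'\rangle.\]

\begin{df}
We let $\cG_\Delta$ be the groupoid of all germs $\langle\xi,x,\eta\rangle$,
with the germ topology. It is a second countable \'etale groupoid with unit
space $X$, and it is effective because it is a groupoid of germs.
\end{df}

\begin{lma}\label{lma:open}
\begin{enumerate}
\item Every nonempty open subset of $X$ contains a set $\theta_U(N)$, where $U$
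is a slice and $N$ is a neighborhood in $X$ of a point of $B$.
\item For such a neighborhood $N$, there are infinitely many types $e$ such
that $[b,a,0]x\in N$ for all $b\in\Omega$, all letters $a$ of type $e$, and all
$x\in X$ with $x_0=[b]$.
\item No nonzero $\lambda\in\Delta$ fixes a nonempty open subset of $X$
pointwise.
\end{enumerate}
\end{lma}
\begin{proof}
(1). The set contains a finite path, and this has the form $\xi x$ with
$x\in B$.

(2). There are a nonempty open set $O\subseteq B$ and an integer $m$ such that
$N$ contains every path $y$ with $y_0\in O$ and with $y_1$ of type greater than
$m$. Now use Lemma~\ref{lma:dense}.

(3). Suppose that $\lambda\neq0$ fixes $\theta_U(N)$ pointwise, with $U$ and
$N$ as in~(1). Let $y\in N$, and let $\xi\in U$ satisfy $s(\xi)=y_0$. Then
$p(\lambda\xi)=p(\xi)$, so $\lambda\xi=\xi\mu$ for some $\mu\in\Delta$, and
$\mu y=y$ by cancellation. Since the left action is free, we have $\mu\neq0$.
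Since $p$ is a covering, we may shrink $N$ so that $\mu$ does not depend on
$y$. By~(2), $\mu$ then fixes paths $p([b,a,0])$ of length one with $a$ of
arbitrarily large type $e$. This forces
$\mu\in\rho_e(\Lambda)=\Lambda_{>k_e}$ for infinitely many $e$, which is
impossible.
\end{proof}

\begin{prop}\label{prop:groupoid}
The groupoid $\cG_\Delta$ is Hausdorff and minimal. A germ
$\langle\xi,x,\eta\rangle$ is a unit only if $\xi=\eta$. The map
$\xi\mapsto\langle\xi,s(\xi)\rangle$ is a homeomorphism from $T$ onto the
closed set of arrows with source in $B$.
\end{prop}
\begin{proof}
Minimality follows from parts~(1) and~(2) of Lemma~\ref{lma:open}.

Let $U$ and $U'$ be slices such that $\theta_U=\theta_{U'}$ on a nonempty open
set $N$. Since $N$ contains finite paths, the elements of $U$ and $U'$ have the
same length. Let $y\in N$, and let $\xi'\in U$ and $\eta'\in U'$ have source
$y_0$. Then $\xi'=\eta'\lambda$ and $\lambda y=y$, where $\lambda\in\Delta$ is
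a locally constant function of $y$. By Lemma~\ref{lma:open}(3) we get
$\lambda=0$, that is, $\xi'=\eta'$. It follows by continuity that if
$\langle\xi,x,\eta\rangle$ is in the closure of the unit space, then
$\xi=\eta$. Hence the unit space is closed, and $\cG_\Delta$ is Hausdorff.

If $\eta x\in B$, then $\eta\in T^0$ is invertible, so the last map in the
statement is onto. It is injective by the previous paragraph, and it is a
homeomorphism because it is a continuous bijection of \'etale spaces over $B$.
\end{proof}

From now on we regard $T$ as a closed subset of $\cG_\Delta$. For
$f\in C_c(T^1)$, define $t(f)\in C_c(\cG_\Delta)$ by
$t(f)(\langle\xi,x\rangle)=f(\xi)$ for $\xi\in T^1$, and by zero on all other
arrows. If $\xi x=\xi'x'$ with $\xi,\xi'\in T^1$, then $\xi'\in\xi\Delta$. Thus
$t(f)^*t(g)$ is supported on the germs of the elements of $\Delta$, and its
value at the germ of $\lambda$ at $x$ is
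\begin{equation}\label{eq:inner}
\sum_{\xi\in T^1,\ s(\xi)=\lambda x_0}\overline{f(\xi)}\,g(\xi\lambda).
\end{equation}

\begin{prop}\label{prop:amenable}
The groupoid $\cG_\Delta$ is amenable.
\end{prop}
\begin{proof}
Let $D\subseteq C^*(\cG_\Delta)$ be generated by the continuous functions of
$x_0$ and by the unitaries implementing $\Delta$. It is a quotient of
$C(B)\rtimes\Delta$, and hence nuclear. Let $E$ be the closure of
$t(C_c(T^1))$. Then $DED\subseteq E$, and $E^*E\subseteq D$ by
\eqref{eq:inner}. Thus $E$ is a $C^*$-correspondence over $D$, and $C^*(D,E)$
is a quotient of its Toeplitz algebra. By (F2) and (F3), it suffices to show
that $C^*(D,E)=C^*(\cG_\Delta)$.

Let $j\geq 1$ and let $\xi=\xi_1\cdots\xi_j\in T^j$, with $\xi_i\in T^1$.
Choose $f_i$ supported in a small slice, with $f_i(\xi_i)=1$. Then
$a=t(f_1)\cdots t(f_j)$ is supported in a bisection and equals one at every
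germ $\langle\xi,x\rangle$. Moreover, $aa^*$ is a function of $x_j$ which
equals one at $p(\xi)$ and vanishes outside a small neighborhood of it.
Together with the functions of $x_0$, these separate the points of $X$, so
$C(X)\subseteq C^*(D,E)$. Taking products and adjoints, we find for every arrow
an element of $C^*(D,E)\cap C_c(\cG_\Delta)$ which is supported in a bisection
and is nonzero at that arrow. A partition of unity now shows that
$C_c(\cG_\Delta)\subseteq C^*(D,E)$.
\end{proof}

\section{Finite and infinite projections}

In this section we prove Theorem~\ref{thmA}. We take $\Delta=\Lambda$, and set
$\cG=\cG_\Lambda$ and $A=C^*(\cG)$. Infiniteness comes from the fact that the
first $2n+2$ spheres have small dimension.

\begin{prop}\label{prop:infinite}
The algebra $M_{n+1}(A)$ is properly infinite.
\end{prop}
\begin{proof}
Fix $e\leq 2n+2$, so that the letters of type $e$ are $(e,0)$ and $(e,z_1)$.
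Regard $S_e=S^{2n}$ as a subset of the unit sphere of $\C^{n+1}$ by means of a
real linear isometry. On the piece $P_e$ of elements $[b,(e,\alpha),0]$, define
\[u([b,(e,0),0])=b(\emptyset,e)\quad\mbox{and}\quad
u([b,(e,z_1),0])=-b(\emptyset,e).\]
This is compatible with the action of $W$. For $\xi\in P_e$, we have
$\xi\lambda\in P_e$ if and only if $\lambda\in\{0,z_1\}$, and
$u(\xi z_1)=-u(\xi)$.

Fix a unit vector $\varepsilon\in\C^{n+1}$, and let
$f_1,\ldots,f_{n+1}\in C_c(T^1)$ be the coordinates of $(\varepsilon+u)/2$,
extended by zero outside $P_e$. Let $y_e\in M_{n+1,1}(A)$ be the column with
entries $t(f_i)$. Each fiber of $s\colon P_e\to B$ consists of two points, at
which $u$ takes opposite values. By \eqref{eq:inner}, the coefficients of
$y_e^*y_e$ at $\lambda=0$ and $\lambda=z_1$ are
\[\tfrac14\|\varepsilon+u\|^2+\tfrac14\|\varepsilon-u\|^2=1
\quad\mbox{and}\quad
\tfrac12\operatorname{Re}\langle\varepsilon+u,\varepsilon-u\rangle=0,\]
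and the others vanish. Hence $y_e^*y_e=1$. Similarly, $y_e^*y_f=0$ for
$e\neq f$. Thus $(y_1,\ldots,y_{2n+2})$ is an isometry in $M_{n+1,2n+2}(A)$.
\end{proof}

To prove finiteness, we consider the $\Lambda$-invariant labellings, where the
isotropy is as large as possible, and the character $\chi$ of $\Lambda$ given
by $\chi(z_i)=-1$ for all $i$.

Let $b\in\cL_0^\Lambda$. By Proposition~\ref{prop:groupoid}, the arrows with
source $[b]$ are the elements $[b,v,\mu]$, and the isotropy group at $[b]$ is
$\Lambda$. It acts on these arrows through the free action
\begin{equation}\label{eq:action}
(v,\mu)\mapsto(\lambda v,\mu+\lambda|_v)
\end{equation}
on $V\times\Lambda$. Fix a set $I\subseteq V\times\Lambda$ of representatives
for the orbits of \eqref{eq:action}. It contains exactly one pair with
$v=\emptyset$. For $f\in C_c(\cG)$, define $\widehat f_b\colon I\to\C$ by
\[\widehat f_b(v,\mu)=\sum_{\lambda\in\Lambda}\chi(\lambda)\,
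f\big([b,v,\mu]\lambda\big).\]
The support of $f$ meets only finitely many pieces of $T$. Hence
$\widehat f_b$ is supported in a finite set which does not depend on $b$, and
it depends continuously on $b$.

\begin{lma}\label{lma:state}
For every $b\in\cL_0^\Lambda$, there is a state $\omega_b$ on $A$ such that
\[\omega_b(f^*g)=\sum_{(v,\mu)\in I}\overline{\widehat f_b(v,\mu)}\,
\widehat g_b(v,\mu)\qquad\mbox{for all } f,g\in C_c(\cG).\]
\end{lma}
\begin{proof}
Compressing the regular representation at $[b]$ to the $\ell^2$-space of the
isotropy group gives a unital completely positive map $A\to C^*_r(\Lambda)$,
which extends the restriction of functions. Let $\omega_b$ be its composition
with $\chi$. Then
\[\omega_b(f^*g)=\sum_{s(\gamma)=[b]}\overline{f(\gamma)}
\sum_{\lambda\in\Lambda}\chi(\lambda)g(\gamma\lambda),\]
and the formula follows by grouping the arrows $\gamma$ into $\Lambda$-orbits.
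\end{proof}

By a \emph{fresh orbit} we mean a $\Lambda$-orbit of fresh slots. Each fresh
orbit $O$ has a type $e(O)$ and a depth, and it contributes a factor $S_{e(O)}$
to $\cL_0^\Lambda$. The next lemma is the source of our line bundles.

\begin{lma}\label{lma:sign}
Let $O$ be a fresh orbit, let $b\in\cL_0^\Lambda$, and let $b'$ be obtained
from $b$ by changing the sign of the labels on $O$. For $f\in C_c(\cG)$ and
$(v,\mu)\in I$, we have
\[\widehat f_{b'}(v,\mu)=\begin{cases}
-\widehat f_b(v,\mu)&\mbox{if $v$ passes through a slot of $O$,}\\
\phantom{-}\widehat f_b(v,\mu)&\mbox{otherwise.}\end{cases}\]
\end{lma}
\begin{proof}
Let $g\in W$ be the indicator function of $O$, and note that $g^2$ is the
identity. Write $e=e(O)$, let $j$ be the depth of $O$, and set
$\lambda=z_{k_e+1+j}$. If $v$ does not pass through $O$, then $gv=v$. Otherwise
$v=v_0(e,\alpha)w$ with $(v_0,e)\in O$. Since $k_e\geq\ell(v_0)$,
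Lemma~\ref{lma:stab} shows that $\lambda$ fixes $v_0$ and that
$\lambda|_{v_0}=\zeta_e$. Since $\rho_e(\zeta_e)=0$, we get
\[\lambda v=v_0(e,\alpha+\zeta_e)w=gv\quad\mbox{and}\quad\lambda|_v=0.\]
In particular, $g$ preserves every $\Lambda$-orbit of slots. As $b$ is constant
on these orbits, it follows that $gb=b'$. Thus $[b',v,\mu]=[b,gv,\mu]$. This
equals $[b,v,\mu]\lambda$ if $v$ passes through $O$, and $[b,v,\mu]$ otherwise.
The result follows because $\chi(\lambda)=-1$.
\end{proof}

Every nonempty word passes through at least one fresh slot. For a fresh orbit
$O$, let $I_O$ be the set of those $(v,\mu)\in I$ such that the last fresh slot
through which $v$ passes belongs to $O$.

\begin{lma}\label{lma:count}
For every fresh orbit $O$, we have $|I_O|\leq N_{e(O)}$.
\end{lma}
\begin{proof}
Fix $(v_0,e)\in O$. By Lemma~\ref{lma:runs}(1), each pair in $I_O$ is
equivalent under \eqref{eq:action} to a pair $(v,\mu)$ with
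$v=v_0(e,\alpha)w$ and $w\in R_e$. By Lemma~\ref{lma:stab}, we may use the
stabilizer of $v_0$ to arrange that $\alpha\in\Lambda_{\leq\ell(v_0)}$, and
then the stabilizer of $v$ to arrange that $\mu\in\Lambda_{\leq\ell(v)}$. Both
$\ell(v_0)$ and $\ell(v)$ are at most $k_e$, by freshness and
Lemma~\ref{lma:runs}. This leaves at most $4^{k_e}|R_e|$ possibilities.
\end{proof}

\begin{thm}\label{thm:finite}
There is no isometry in $M_{n,n+1}(A)$.
\end{thm}
\begin{proof}
Suppose that there is one. Then there is $a\in M_{n,n+1}(C_c(\cG))$ with
$\|a^*a-1\|<1$. Choose a finite set $J\subseteq I$, containing the pair with
$v=\emptyset$, which supports $(\widehat{a_{ij}})_b$ for all $i$, $j$ and
$b\in\cL_0^\Lambda$. The columns of $a$ then give continuous maps
\[\sigma_1,\ldots,\sigma_{n+1}\colon\cL_0^\Lambda\to(\C^n)^J.\]
By Lemma~\ref{lma:state}, the Gram matrix of
$\sigma_1(b),\ldots,\sigma_{n+1}(b)$ is $(\mathrm{id}\otimes\omega_b)(a^*a)$,
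which is invertible. These vectors are therefore linearly independent for every
$b$.

Let $\mathcal O$ be the finite set of fresh orbits through which the words
appearing in $J$ pass. Fix all coordinates of $\cL_0^\Lambda$ other than those
indexed by $\mathcal O$, and set
\[Y=\prod_{O\in\mathcal O}S_{e(O)}/\{\pm1\}
=\prod_{O\in\mathcal O}\R P^{2nN_{e(O)}}.\]
Let $L_O$ be the tautological real line bundle of the factor indexed by $O$.
For $v\in V$ appearing in $J$, let $L_v$ be the tensor product of the $L_O$
over the fresh orbits through which $v$ passes. By Lemma~\ref{lma:sign}, the
maps $\sigma_j$ and $i\sigma_j$ descend to $2n+2$ pointwise linearly
independent sections of the real vector bundle $\R^{2n}\oplus Q$ over $Y$,
where
\[Q=\bigoplus_{(v,\mu)\in J,\ v\neq\emptyset}L_v^{\oplus 2n}.\]
Thus $Q$ is stably isomorphic to a bundle of smaller rank, and its top
Stiefel--Whitney class vanishes. We reach a contradiction by proving the
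following.

\textbf{Claim:} \emph{the top Stiefel--Whitney class of $Q$ is nonzero.}
With $t_O=w_1(L_O)$, we have
\[H^*(Y;\Z_2)=\Z_2[t_O\colon O\in\mathcal O]\big/
\big(t_O^{2nN_{e(O)}+1}\colon O\in\mathcal O\big).\]
The class in question is the product of the $w_1(L_v)^{2n}$, where $w_1(L_v)$
is the sum of the $t_O$ over the fresh orbits through which $v$ passes. Order
the monomials lexicographically, giving priority to variables of greater depth.
If $(v,\mu)\in I_O$, then the leading term of $w_1(L_v)$ is $t_O$. Hence the
product, computed in the polynomial ring, has leading term
\[\prod_{O\in\mathcal O}t_O^{2n|J\cap I_O|}.\]
By Lemma~\ref{lma:count}, this monomial does not belong to the ideal above.
Since the ideal is generated by monomials, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Propositions~\ref{prop:groupoid} and~\ref{prop:amenable}, the effective
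groupoid $\cG$ is Hausdorff, minimal and amenable. In particular, $A$ is
simple. If $M_n(A)$ were infinite, then it would be properly infinite by (F4).
Since $n+1\leq 2n$, this would contradict Theorem~\ref{thm:finite}. Thus
$M_k(A)$ is finite for $k\leq n$. For $k>n$, it is infinite by
Proposition~\ref{prop:infinite}, and hence properly infinite.
\end{proof}

\begin{cor}\label{cor:K}
The groupoid $\cG$ has no invariant probability measure and does not have
dynamical comparison, and $C^*(\cG)$ is not $\mathcal Z$-stable. There is a
minimal, effective, amenable \'etale groupoid $\cG'$ such that $C^*(\cG)$ and
$C^*(\cG')$ are unital, traceless and have the same $K$-theory (including the
class of the unit), but are not Morita equivalent.
\end{cor}
\begin{proof}
An invariant probability measure would induce a tracial state on $A$, which is
ruled out by Proposition~\ref{prop:infinite}. Since $A$ is not purely infinite,
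comparison fails by \cite{Ma}, and $\mathcal Z$-stability fails by \cite{GJS}.
For $\cG'$, take the product of $\cG$ with the usual groupoid of
$\mathcal O_\infty$, so that $C^*(\cG')=A\otimes\mathcal O_\infty$.
\end{proof}

\section{A principal groupoid without comparison}

In this final section we prove Theorem~\ref{thmB}. An \'etale groupoid with
compact unit space and no invariant probability measure has \emph{dynamical
comparison} if, for every nonempty open set $O$ of units, there are finitely
many open bisections whose sources cover the unit space and whose ranges are
pairwise disjoint subsets of $O$.

We take $\Delta=\{0\}$, and write $\cG_0$ for the resulting groupoid and
$[b,v]$ for $[b,v,0]$. Now $p$ is the identity, so the continuous cocycle
$c(\langle\xi,x,\eta\rangle)=|\xi|-|\eta|$ is injective on every isotropy
group. (The cocycle is well defined because it records the change in length of
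nearby finite paths.) Fix an irrational $\vartheta\in\T=\R/\Z$, and let $\cH$
be the transformation groupoid of the action of $\cG_0$ on $X\times\T$ given by
\[\gamma\cdot(s(\gamma),t)=(r(\gamma),t+c(\gamma)\vartheta).\]
Then $\cH$ is a Hausdorff, \'etale, principal groupoid, and it is amenable
because $\cG_0$ is. We regard $C_c(\cG_0)$ and $C(\T)$ as subalgebras of
$C_c(\cH)$.

\begin{prop}\label{prop:kirchberg}
The groupoid $\cH$ is minimal, and $C^*(\cH)$ is a Kirchberg algebra.
\end{prop}
\begin{proof}
For each type $e$, let $s_e$ be $2^{-(k_e+1)/2}$ times the image under $t$ of
the indicator function of the piece of elements $[b,(e,\alpha)]$. By
\eqref{eq:inner}, the $s_e$ are isometries with orthogonal ranges.

Let $f\in C(X\times\T)$ be positive and nonzero. By Lemma~\ref{lma:open}(1),
some open bisection maps a set $N\times J$ into $\{f>0\}$, where $N$ is a
neighborhood of a point of $B$ and $J$ is an open arc. Choose
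$g_1,\ldots,g_m\in C(\T)_+$ with $\sum_jg_j^2=1$ and
$\operatorname{supp}(g_j)+j\vartheta\subseteq J$. Choose distinct types
$e_1,\ldots,e_m$ as in Lemma~\ref{lma:open}(2). Then
\[y=\sum_{j=1}^ms_{e_j}s_1^{j-1}g_j\]
is an isometry in $C_c(\cH)$, and the range of its support is a compact subset
$K$ of $N\times J$. In particular, every orbit meets $N\times J$, so $\cH$ is
minimal. There is $w\in C_c(\cH)$, supported in the bisection above, such that
the function $w^*fw$ equals one on $K$. Hence $(wy)^*f(wy)=1$. By (F1) and
(F2), $C^*(\cH)$ is simple, purely infinite and nuclear.
\end{proof}

In particular, $\cH$ has no invariant probability measure. The next result
therefore completes the proof of Theorem~\ref{thmB}.

\begin{thm}
There are no open bisections $U_1,\ldots,U_q$ of $\cH$ whose sources cover
$X\times\T$ and whose ranges are pairwise disjoint subsets of
$(X\setminus B)\times\T$.
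\end{thm}
\begin{proof}
Suppose that there are. Choose a partition of unity $(h_i)$ subordinate to the
sources, and distinct complex numbers $\beta_i$ of modulus one. Let
$\varphi\in C_c(\cH)$ be equal to $\beta_i\,h_i\circ s$ on $U_i$, and zero
elsewhere. For $b\in\Omega$ and $v\in V$, write $\varphi(b,v)$ for its value at
the arrow $[b,v]$ with source $([b],0)$. Then $\varphi(gb,gv)=\varphi(b,v)$ for
$g\in W$, and $\varphi(b,\emptyset)=0$. Moreover, for each $b$:
\begin{equation}\label{eq:once}
\mbox{$v\mapsto\varphi(b,v)$ is nonzero, and takes no nonzero value twice.}
\end{equation}

By compactness, there is $m$ such that $\varphi(b,v)=0$ unless the length and
all the types of $v$ are at most $m$. Let $\Sigma$ be the finite set of slots
that are not frozen, have depth less than $m$, and involve only types at most
$m$. The elements of $W$ supported in $\Sigma$ form a group $W_0$ of order
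$2^{|\Sigma|}$. Choose a base point in each $S_e$, and let $M\subseteq\cL_0$ be
the set of admissible labellings which take the base point at every slot that
is neither frozen nor in $\Sigma$. Then $M\cong\prod_{(v,e)\in\Sigma}S_e$.
Since the elements of $W_0$ vanish on frozen slots, they preserve the
prescribed values in Definition~\ref{df:adm}. Thus $W_0$ acts freely on $M$.

Let $R_e'\subseteq R_e$ be the set of words $w$ such that every slot through
which $(e,0)w$ passes, other than the first, is frozen. For
$\sigma=(v,e)\in\Sigma$ and $b\in M$, let $\Psi_\sigma(b)$ be the complex
vector with entries
\[\varphi\big(b,v(e,\alpha)w\big)-\varphi\big(b,v(e,\alpha+\zeta_e)w\big),
\qquad\alpha\in\Lambda_{\leq k_e},\ w\in R_e'.\]
There are at most $N_e$ entries, so we may regard $\Psi_\sigma(b)$ as an
element of $\R^{2nN_e}$. By Lemma~\ref{lma:runs}(1), for $g\in W_0$ and
$w\in R_e'$ we have $g(v(e,\alpha)w)=(gv)(e,\alpha+g(\sigma)\zeta_e)w$. Hence
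\begin{equation}\label{eq:equiv}
\Psi_{g\sigma}(gb)=(-1)^{g(\sigma)}\Psi_\sigma(b).
\end{equation}

\textbf{Claim:} \emph{$\Psi=(\Psi_\sigma)_{\sigma\in\Sigma}$ has a zero.}
The continuous maps satisfying \eqref{eq:equiv} are the sections of a vector
bundle over the closed manifold $M/W_0$, whose rank is the dimension of $M$.
Deleting the last coordinate of each $b(\sigma)$ gives one such map. It is
transverse to zero and has $2^{|\Sigma|}$ zeros, which form a single
$W_0$-orbit. Thus the top Stiefel--Whitney class of the bundle is nonzero, and
the claim follows.

Let $b$ be a zero of $\Psi$, and choose $u\in V$ with $\varphi(b,u)\neq0$. Then
$u$ is nonempty, and the last slot $(v,e)$ through which it passes that is not
frozen belongs to $\Sigma$. Thus $u=v(e,\alpha)w$ with $w\in R_e'$. Since
$\Psi_{(v,e)}(b)=0$, the function $\varphi(b,\cdot)$ takes the same value at
$u$ and at $v(e,\alpha+\zeta_e)w$. This contradicts \eqref{eq:once}.
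\end{proof}

\begin{rem}\label{rem:partial}
The transformation groupoid of a partial action of a discrete group is a
disjoint union of open bisections, so each of its connected subsets is a
bisection. This fails for $\cG$ and $\cH$. Indeed, let $b\in\cL_0^\Lambda$, and
move the label at $(\emptyset,1)$ continuously to its negative. This gives a
path of arrows joining $[b,(1,0),0]$ to $[b,(1,z_1),0]$, and these are distinct
arrows with the same source. Both proofs above rest on this monodromy. Other
\'etale groupoids that do not come from partial actions are studied in
\cite{BK}.
\end{rem}

\end{document}
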